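\documentclass[11pt,leqno]{amsart}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,esint,enumitem,mathrsfs,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sfn}{\mathsf{n}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\hF}{\widehat{F}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\mb}[1]{\llbracket #1\rrbracket}
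\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator*{\osc}{osc}

\title[Regularity and branch sets of $Q$-valued $C^1$ minimal graphs]{Regularity and Branch Sets of $Q$-valued $C^1$ Minimal Graphs, and Compactness of Stable Minimal Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Stanbury recently proved that a $Q$-valued $C^1$ harmonic function is $C^{1,\al}$, that its derivative is energy minimising, and that its branch set is countably $(n-2)$-rectifiable. We prove these conclusions for $Q$-valued $C^1$ weak solutions of the minimal surface system, in every dimension and codimension and for every $Q$. No H\"older or Sobolev condition is imposed on the derivative, and the slope need not be small. We also prove that the branch set has vanishing $2$-capacity, and that the set where all sheets touch obeys the sharp Minkowski estimate.

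The capacity statement was conjectured for $C^{1,\al}$ graphs of codimension one. By a reduction due to Luchese, it implies that two-sided stable minimal immersions with singular set of vanishing $2$-capacity form a compact class in every dimension.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{$Q$-valued $C^1$ Minimal Graphs}
Let $n\geq2$ and $k,Q\geq1$, and let $\Omega\subseteq\R^n$ be open. For $P\in\R^{k\times n}$ put $g(P):=I+P^TP$ and $\mathrm A(P):=\sqrt{\det g(P)}\,Pg(P)^{-1}$. We call $u\in C^1(\Omega;\A_Q(\R^k))$ a \emph{$Q$-valued $C^1$ minimal graph} if
\begin{equation}\label{eq:weak}
\int\sum_{\ell=1}^Q\mathrm A(Du^\ell):D\bigl(\psi(x,u^\ell(x))\bigr)=0\quad\text{for all }\psi\in C^1_c(\Omega\times\R^k;\R^k).
\end{equation}
The left side is the first variation of area along a vertical vector field, so \eqref{eq:weak} holds whenever the graph of $u$ is a stationary varifold. The \emph{branch set} $\B_u$ consists of the points near which $u$ is not a sum of $Q$ single-valued $C^1$ functions. We write $\CK_u$ for the set where all $Q$ sheets have the same value and the same derivative.

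If $g$ is replaced by the identity, the $C^1$ solutions of \eqref{eq:weak} are exactly the $Q$-valued $C^1$ harmonic functions of Stanbury \cite[Theorem 2.2 and Section 3.1]{St}. His main theorem says that the derivative of such a function is locally Dirichlet minimising and has the same branch set. H\"older continuity of the derivative and rectifiability of the branch set follow. The proof uses linearity at the outset: the average-free part of a harmonic function is harmonic.

Our main theorem carries these results over to the nonlinear system:

\begin{thm}\label{thm:main}
Let $u:B_1\to\A_Q(\R^k)$ be a $Q$-valued $C^1$ minimal graph. Then:
\begin{enumerate}
\item $u\in W^{2,2}_{\rm loc}\cap C^{1,\al}_{\rm loc}$ for some $\al=\al(n,k,Q)>0$.
\item $\B_u=\B_{Du}$, and on every ball $B\Subset B_1$ the map $Du$ minimises
\[
\mathscr J(G):=\int_B\sum_{\ell=1}^Q\bigl(|DG^\ell|^2+|g(G^\ell)^{-1}:DG^\ell|^2-|\dv G^\ell|^2\bigr)
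\]
among $Q$-valued $W^{1,2}$ maps with the same trace.
\item $\B_u$ is countably $(n-2)$-rectifiable and has vanishing $2$-capacity.
\end{enumerate}
\end{thm}

At points of full multiplicity we have a quantitative estimate, whose exponent is sharp in view of the graph $\{w^Q=z^{Q+1}\}\times\R^{n-2}$:

\begin{thm}\label{thm:mink}
Let $u:B_1\to\A_Q(\R^k)$ be a $Q$-valued $C^1$ minimal graph which is not $Q$ copies of a single-valued function. Then for every compact $\CS\subseteq\CK_u$,
\[
\CH^{n-2}(\CS)<\infty\quad\text{and}\quad\CH^n(\{x:\dist(x,\CS)<r\})\leq C(\CS,u)\,r^2\quad\text{for all }r\in(0,1).
\]
When $Q=2$, this applies to every compact subset of $\B_u$.
\end{thm}

The proof also gives the following, which Luchese \cite{Lu3} obtained for $C^{1,\al}$ functions:

\begin{cor}\label{cor:sheet}
If the graphs of $u_1,\dots,u_Q\in C^1(B_1;\R^k)$ add up to a stationary varifold, then each $u_i$ is an analytic solution of the minimal surface system.
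\end{cor}

\begin{remark}
These statements compare with earlier work as follows.
\begin{itemize}[leftmargin=2em]
\item[(a)] With $g\equiv I$, the functional $\mathscr J$ is the Dirichlet energy, and Theorems \ref{thm:main} and \ref{thm:mink} correspond to \cite[Theorems 1.1--1.4]{St}.
\item[(b)] For general $Q$, H\"older continuity of $Du$ was known when $u\in W^{2,2}_{\rm loc}$ is \emph{assumed}; see \cite[Theorems 1.14 and 1.20]{St} and \cite{Lu2}. The Schauder estimates of \cite{Lu1} assume $u\in C^{1,\gamma}$. Theorem \ref{thm:main}(1) removes the Sobolev hypothesis from \cite[Theorem 1.20]{St}. For $Q=2$, stationary graphs are treated in \cite{SW}, and under a Lipschitz hypothesis in \cite{BKMW}.
\item[(c)] For $n,Q\geq3$, Theorems \ref{thm:main}(3) and \ref{thm:mink} are, to our knowledge, new even for $C^{1,\gamma}$ graphs. The best previous bound was $\dim_\CH\B_u\leq n-2$, proved in \cite{Lu1} using \cite{KMW}. It does not imply vanishing capacity. Rectifiability was known for $Q=2$ \cite{KW}, and discreteness for $n=2$, $k=1$ \cite{St}. For arbitrary stationary integral varifolds, the bound $n-1$ on the dimension of the singular set appears in the preprint \cite{OAI}, which we do not use.
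\item[(d)] Given part (1) of Theorem \ref{thm:main}, part (2) is essentially contained in \cite{St}, where $\mathscr J$ is introduced. We include its short proof.
\item[(e)] We do not prove that all of $\B_u$ has locally finite $\CH^{n-2}$-measure when $Q\geq3$. Nor do we decide whether, as in the harmonic case, it is enough to impose the system on $B_1\setminus\B_u$. By (F4) below this is enough if $\B_u$ has locally finite $\CH^{n-1}$-measure.
\end{itemize}
\end{remark}

The proof is an induction on $Q$ with two main steps. The first shows that $D^2u$ is square integrable across $\CK_u$. Distinct sheets carry distinct metrics, so differences of their derivatives satisfy no evident maximum principle. We slide the sheets over one another so that corresponding points have almost the same metric (Lemma \ref{lem:slide}). The failure of the maximum principle is then quadratic in the curvature, and can be integrated against a Green function. This bounds the average-free part of $Du$ by a power of an equilibrium potential vanishing on $\CK_u$, which is enough for a cutoff argument. This is the main new idea of the paper.

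The second step estimates $\CK_u$ by a frequency function, following Almgren \cite{Alm} and Garofalo--Lin \cite{GL}, with a polynomial weight as in \cite{Kuk}. To exclude infinite order of vanishing we use a stopping radius modelled on the Whitney decomposition of De Lellis--Spadaro \cite{DLS16}, but no centre manifold is constructed. The measure estimate follows the scheme of Naber--Valtorta \cite{NV}, which was applied to Dirichlet minimisers in \cite{DLMSV}.

\subsection{Applications to Stable Minimal Hypersurfaces}
Bellettini \cite{Bel} raised the question of compactness for stable minimal immersions with branch points. Building on the sheeting theorems of \cite{Bel,WZ}, Stanbury settled the case $n=2$ \cite[Theorem 1.17]{St}. He left open whether the singular set of a limit has vanishing $2$-capacity when $n\geq3$ \cite[Remark 1.18(a)]{St}. Luchese \cite[Theorem 12]{Lu2} reduced compactness to a conjecture on the capacity of branch sets. Theorem \ref{thm:main}(3) proves that conjecture, and so we obtain:

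\begin{thm}\label{thm:compact}
Let $n\geq2$. Let $M_j$ be properly immersed, two-sided, stable minimal hypersurfaces in $B^{n+1}_2\setminus Z_j$ with uniformly bounded mass, where $Z_j$ is closed and has vanishing $2$-capacity relative to $M_j$. Then a subsequence converges as varifolds, and the limit is represented by a two-sided stable minimal immersion outside a closed set of vanishing relative $2$-capacity.
\end{thm}

\subsection{Preliminaries}
We use the notation of \cite{DLS11} for $Q$-valued maps. As in \cite{Lu1,St}, $u\in C^1$ means that $u$ is differentiable and its $1$-jet $j_1u=\sum_\ell\mb{(u^\ell,Du^\ell)}$ is continuous, and $u\in W^{2,2}$ means $j_1u\in W^{1,2}$. Let $u_a$ be the average of $u$. Throughout,
\[
v:=\sum_\ell\mb{u^\ell-u_a},\qquad F:=Du,\qquad F_a:=Du_a,\qquad V:=Dv .
\]
Squared norms and inner products are summed over the sheets. For $G$ with values in $\A_Q(\R^{k\times n})$, we take $\dv G$ sheet by sheet and set $|\curl G|^2:=\sum_\ell\sum_{i<j}|D_iG^\ell_j-D_jG^\ell_i|^2$.

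Let $\Sigma_u$ be the closed set of points near which the number of distinct points of $j_1u$ is not constant. A set is \emph{thin} if it is contained in a countable union of compact sets of finite $\CH^{n-2}$-measure. Besides scalar elliptic theory \cite[Chapter 8]{GT}, and Schauder theory and analyticity for elliptic systems \cite{Mor}, we use the following facts.

\begin{itemize}[leftmargin=3em]
\item[(F1)] If $u\in C^1$ and $j_1u(x)=\sum_iQ_i\mb{(z_i,P_i)}$ with distinct $(z_i,P_i)$, then near $x$ we have $u=\sum_iu^{(i)}$, where $u^{(i)}\in C^1$ and $j_1u^{(i)}(x)=Q_i\mb{(z_i,P_i)}$ \cite[Proposition 2.6]{Lu1}.
\item[(F2)] On a ball $B$, the integral $\int_B(|DG|^2-|\dv G|^2-|\curl G|^2)$ depends only on the trace of $G\in W^{1,2}$. See \cite[Lemma 3.9]{Lu1} and the proof of \cite[Proposition 2.4]{St}.
\item[(F3)] There is $\al_0=\al_0(n,k,Q)\in(0,1]$ such that a Dirichlet minimiser $G:B_r\to\A_Q(\R^{k\times n})$ with $W^{1,2}$ trace satisfies $(n-2+2\al_0)\int_{B_r}|DG|^2\leq r\int_{\partial B_r}|D_{\rm tan}G|^2$. An average-free local Dirichlet minimiser on a ball either vanishes identically or vanishes on a set of dimension at most $n-2$ \cite[Propositions 3.10 and 3.22]{DLS11}.
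\item[(F4)] Let $Y$ and $h$ be continuous, and let $\dv Y=h$ weakly outside a closed set $\Gamma$ of locally finite $\CH^{n-1}$-measure. Then $\dv Y=h$ everywhere.
\item[(F5)] A relatively closed thin subset $Z$ of an open set is $\CH^{n-1}$-null and has vanishing $2$-capacity. Hence if $Y\in L^2_{\rm loc}$, $h\in L^1_{\rm loc}$ and $\dv Y=h$ off $Z$, then $\int Y\cdot D\phi=-\int h\phi$ for all bounded, compactly supported $\phi\in W^{1,2}$.
\end{itemize}
To see (F4), let $\zeta$ be a test function and cover $\Gamma\cap\spt\zeta$ by small balls $B_{r_i}(x_i)$ with $\sum r_i^{n-1}\leq C$. Take a partition of unity $\chi_i$ near this set, supported in comparable balls, with $|D\chi_i|\leq C/r_i$ \cite{HP}. Then $\langle\dv Y-h,\zeta\rangle=\sum_i\langle\dv(Y-Y(x_i))-h,\chi_i\zeta\rangle$, which tends to zero with $\max r_i$.

\begin{lem}\label{lem:split}
If $u$ is a $C^1$ minimal graph, then so is each $u^{(i)}$ in \textup{(F1)}.
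\end{lem}
\begin{proof}
Work near $x$, and let $\Gamma$ be the closed set where two different pieces $u^{(i)},u^{(j)}$ share a value. If $z_i\neq z_j$, this pair contributes nothing. Otherwise choose unit vectors $\xi,e$ with $\xi\cdot(P_i-P_j)e>0$. The difference between an ordered value of $\xi\cdot u^{(i)}$ and one of $\xi\cdot u^{(j)}$ is Lipschitz, and its derivative in direction $e$ is bounded below by a positive constant. So $\Gamma$ lies in finitely many Lipschitz hypersurfaces.

Given $\psi$, put $Y:=\sum_\ell\mathrm A(Du^{(i),\ell})^T\psi(x,u^{(i),\ell})$, and let $h$ be the integrand of \eqref{eq:weak} for $u^{(i)}$. Both are continuous. Cutting off in the target shows that $\dv Y=h$ off $\Gamma$. By (F4), $\int h=0$.
\end{proof}

Thus, off $\Sigma_u$, a $C^1$ minimal graph is locally a sum of analytic solutions, any two of which either coincide or have different $1$-jets at every point. In particular $\B_u\subseteq\Sigma_u$.

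\textbf{Normalisation.} Let $j_1u(x_0)=Q\mb{(z_0,P_0)}$, and put $S:=g(P_0)^{-1/2}$ and $T:=P_0S$. We replace $u$ by $r^{-1}\bigl(u(x_0+rSx)-z_0\bigr)-Tx$. Given $\eps>0$, for small $r$ the new function is defined on $B_8$ and satisfies
\[
j_1u(0)=Q\mb{0},\qquad |F|\leq\eps .
\]
We then call $u$ \emph{normalised}. The metric induced on a sheet is now $\sg(F^\ell)$, where
\[
\sg(P):=S^2+(T+P)^T(T+P),\qquad\sg(0)=I .
\]
For smooth $w$ one has $\dv\mathrm A(Dw)=\sqrt{\det g(Dw)}\,(I+DwDw^T)^{-1}(g(Dw)^{-1}:D^2w)$. Let $\sfn(P)$ be the remainder after subtracting from $\det S\,(I+P_0P_0^T)\mathrm A(P_0+PS^{-1})S^{-1}$ its first order Taylor polynomial at $P=0$. Then $\sfn(0)=0$, $D\sfn(0)=0$, and
\begin{equation}\label{eq:forms}
\Delta w+\dv\sfn(Dw)=\mathsf m(Dw)\bigl(\sg(Dw)^{-1}:D^2w\bigr)
\end{equation}
for an invertible matrix $\mathsf m(Dw)$. Testing \eqref{eq:weak} with functions of $x$ alone gives
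\begin{equation}\label{eq:avg}
\Delta u_a+\dv\sfn(F_a)=\dv f,\qquad f:=\sfn(F_a)-\frac1Q\sum_\ell\sfn(F^\ell).
\end{equation}
As a function of $(F^1,\dots,F^Q)$, $f$ vanishes when $V=0$ and has gradient bounded by $C|V|$.

Unless stated otherwise, constants depend only on $n,k,Q,P_0$, and $\eps$ is small in terms of the same quantities.

\section{Strong Solutions}

A $C^1$ minimal graph is \emph{strong} in an open set if it is $W^{2,2}_{\rm loc}$ there, and almost everywhere each $D^2u^\ell$ is symmetric and solves the minimal surface system. For normalised $u$ the system reads $\sg(F^\ell)^{-1}:D^2u^\ell=0$. Replacing $F^\ell$ by $F_a$ in the coefficients, we get
\begin{equation}\label{eq:nondiv}
|\sg(F_a)^{-1}:D^2u_a|+|\sg(F_a)^{-1}:D^2v|\leq C|V||DF|,
\end{equation}
and we also have
\begin{equation}\label{eq:lap}
|\dv F|\leq C|F||DF|,\qquad|\dv V|\leq C|F||DV|+C|V||DF|.
\end{equation}
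In this section $u$ is normalised. We set $\al:=\al_0/3$ and
\[
E(x,r)^2:=r^{2-n}\int_{B_r(x)}|DF|^2,\qquad\omega(x,r):=\sup_{B_r(x)}|V|.
\]
The first lemma applies the comparison argument of \cite[proof of Theorem 1.14]{St} to both $F$ and $V$.

\begin{lem}\label{lem:est}
If $\psi\in W^{1,2}$ has compact support in an open set where $u$ is strong, then
\begin{equation}\label{eq:stab}
\int\psi^2|DF|^2\leq C\eps^2\int|D\psi|^2.
\end{equation}
If $u$ is strong in $B_{2r}(x)$, then $E(x,r)\leq C\eps$, and
\begin{gather}
E(x,s)\leq(s/r)^{2\al}E(x,r)\ \text{ for }s\leq r,\qquad r^\al[F]_{\al;B_{r/2}(x)}\leq CE(x,r),\label{eq:F}\\
\begin{aligned}
\omega(x,r/2)+r^\al[V]_{\al;B_{r/2}(x)}&+r^{1-n/2}\|DV\|_{L^2(B_{r/2}(x))}\\
&\leq Cr^{-n/2}\min\bigl\{\|V\|_{L^2(B_r(x))},\,r^{-1}\|v\|_{L^2(B_r(x))}\bigr\}.
\end{aligned}\label{eq:V}
\end{gather}
\end{lem}
\begin{proof}
Let $G$ be $F$ or $V$, so that $\curl G=0$. For smooth $\psi$, (F2) applied to $\psi G$ gives
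\[
\int\psi^2|DG|^2\leq2\int\psi^2|\dv G|^2+C\int|G|^2|D\psi|^2 .
\]
With \eqref{eq:lap} and a density argument, this proves \eqref{eq:stab}. For $G=V$ we also use \eqref{eq:stab} with test function $\psi|V|$, and obtain
\begin{equation}\label{eq:cacc}
\int\psi^2|DV|^2\leq C\int|V|^2|D\psi|^2 .
\end{equation}

Let $B_\rho(y)\subseteq B_r(x)$ and $\Phi_G(s):=\int_{B_s(y)}|DG|^2$. Compare $G$ on $B_s(y)$ with a Dirichlet minimiser having the same trace. By (F2) and (F3), for almost every $s<\rho$,
\[
\Phi_G(s)\leq\frac{s\,\Phi_G'(s)}{n-2+6\al}+\int_{B_s(y)}|\dv G|^2 .
\]
For $G=F$ this gives $(n-2+4\al)\Phi_F\leq s\Phi_F'$. Then \eqref{eq:F} follows by integration and Morrey's lemma \cite[Proposition 2.14]{DLS11}. For $G=V$ it gives $(n-2+2\al)\Phi_V\leq s\Phi_V'+C\omega(y,\rho)^2\Phi_F$. Integrating, and using the decay of $\Phi_F$ and \eqref{eq:cacc}, we find $s^{2-n}\Phi_V(s)\leq C(s/\rho)^{2\al}\omega(y,\rho)^2$ for $s\leq\rho/2$. Since the ball is arbitrary,
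\begin{equation}\label{eq:Vsup}
\rho^\al[V]_{\al;B_{\rho/2}(y)}+\rho^{1-n/2}\|DV\|_{L^2(B_{\rho/2}(y))}\leq C\omega(y,\rho).
\end{equation}
Interpolation and an integration by parts now give, for every $\theta>0$,
\begin{gather*}
\omega(y,\rho/4)\leq\theta\,\omega(y,\rho)+C_\theta\,\rho^{-n/2}\|V\|_{L^2(B_{\rho/3}(y))},\\
\|V\|^2_{L^2(B_{\rho/3}(y))}\leq C\rho^{n/2-1}\omega(y,\rho)\|v\|_{L^2(B_\rho(y))}.
\end{gather*}
Young's inequality and the absorption lemma \cite[Section 2.8]{Sim} bound $\omega(x,3r/4)$ by the right side of \eqref{eq:V}. The rest of \eqref{eq:V} follows from \eqref{eq:Vsup} by covering.
\end{proof}

The average is smooth up to an error which is small compared with $V$:

\begin{lem}\label{lem:centre}
Let $u$ be strong in $B_{2r}(x)$, and write $E=E(x,r)$, $\omega=\omega(x,r)$. There is a smooth single-valued solution $w$ of $\sg(Dw)^{-1}:D^2w=0$ on $B_{r/2}(x)$, with $|Dw|+r^\al[Dw]_\al\leq C\eps$, such that on $B_{r/4}(x)$
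\[
\sup|F_a-Dw|+r^{1-n/2}\|DF_a-D^2w\|_{L^2}\leq C\omega E,\qquad r\sup|D^2w|\leq CE .
\]
In particular, $|F_a(y)-F_a(y')|\leq C(\omega+|y-y'|/r)E$ for $y,y'\in B_{r/4}(x)$.
\end{lem}
\begin{proof}
Translate and scale so that $x=0$ and $r=1$. On $B_{1/2}$, \eqref{eq:F} gives $\|F_a\|_{C^{0,\al}}\leq C\eps$ and $[f]_\al\leq C\omega E\leq C\eps^2$. By \eqref{eq:forms} and \eqref{eq:avg}, $w=u_a+z$ is a solution if
\[
\Delta z=-\dv\bigl(\sfn(F_a+Dz)-\sfn(F_a)+f-f(0)\bigr)\ \text{ in }B_{1/2},\qquad z=0\ \text{ on }\partial B_{1/2}.
\]
Since $D\sfn(0)=0$, Schauder's estimate makes this a fixed point problem for a contraction of $\{\|z\|_{C^{1,\al}}\leq\eps\}$. The fixed point satisfies $\|z\|_{C^{1,\al}}\leq C\omega E$. By interior regularity $w$ is smooth, and $|D^2w|\leq C\osc_{B_{1/2}}Dw\leq CE$ on $B_{3/8}$. Finally, \eqref{eq:nondiv} gives $|\Delta z|\leq C\eps|D^2z|+C|Dz||D^2w|+C\omega|DF|$. The interior $W^{2,2}$ estimate yields $\|D^2z\|_{L^2(B_{1/4})}\leq C\omega E$.
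\end{proof}

\begin{lem}\label{lem:blow}
Let $u$ be strong near $0$. Let $x_j\to0$, $r_j\downarrow0$, $c_j>0$, and $v_j:=c_jv(x_j+r_j\,\cdot)$. Suppose the $Dv_j$ are uniformly bounded on $B_R$. Then a subsequence of $Dv_j$ converges locally uniformly to a map $V_\infty$, which either vanishes identically or vanishes on a set of dimension at most $n-2$. If $x_j\in\CK_u$, we may also assume $v_j\to v_\infty$ in $C^1_{\rm loc}$, where $Dv_\infty=V_\infty$ and $j_1v_\infty(0)=Q\mb0$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:est}, the maps $V_j:=Dv_j$ are locally bounded in $C^{0,\al}\cap W^{1,2}$. This gives the convergence (see \cite[Lemma 2.5]{Lu1} for the last assertion). We have $\curl V_j=0$, and $\dv V_j\to0$ in $L^2_{\rm loc}$ by \eqref{eq:lap}, \eqref{eq:F} and $F(0)=Q\mb0$.

Near any point $x$, the sheets of $V_j$ and $V_\infty$ split into groups indexed by the distinct points of $V_\infty(x)$. The average of each group of $V_\infty$ is weakly free of divergence and curl, and hence smooth. At almost every $x$, $V_\infty$ is approximately differentiable and sheets with equal values have equal derivatives \cite[Corollary 2.7]{DLS11}. Each $DV^\ell_\infty(x)$ is then the derivative of a group average. So $\dv V_\infty=\curl V_\infty=0$ almost everywhere. By (F2), $V_\infty$ is locally Dirichlet minimising, and (F3) applies.
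\end{proof}

\section{Proofs of the Main Theorems}

Fix $n$ and $k$. The induction is on the following statement.

\textbf{Hypothesis $(\star)_Q$:} If $q<Q$, then every $q$-valued $C^1$ minimal graph $u$ is strong, and $\Sigma_u$ is thin and countably $(n-2)$-rectifiable.

Hypothesis $(\star)_2$ holds because single-valued $C^1$ solutions are analytic \cite{Mor}.

\subsection{Square Integrability of the Second Derivatives}\label{sec:W22}

\begin{prop}\label{prop:strong}
If $(\star)_Q$ holds, then every $Q$-valued $C^1$ minimal graph is strong.
\end{prop}

By Lemma \ref{lem:split}, such a function $u$ is strong off $K:=\CK_u$, and $\Sigma_u\setminus K$ is thin. So we may assume that $u$ is normalised, and must show that it is strong near $0$.

Let $d(x):=\dist(x,K)\leq|x|$. For $x\in B_3\setminus K$ put
\[
B^\kappa(x):=B_{\kappa d(x)}(x),\qquad E(x):=E\bigl(x,\tfrac{d(x)}{10}\bigr),\qquad\sigma(x):=\omega\bigl(x,\tfrac{d(x)}{10}\bigr)+\frac{|v(x)|}{d(x)} .
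\]
The function $\sigma$ is continuous. Since $v$ vanishes on $K$, we have $\sigma(x)\leq2\sup_{B^1(x)}|V|$. Thus $E,\sigma\leq C\eps$. Since $V$ is continuous and vanishes on $K$,
\begin{equation}\label{eq:sigma0}
\sigma(x)\to0\quad\text{uniformly as }d(x)\to0 .
\end{equation}
We use the scalar operator $L:=\dv(aD\,\cdot)$, where $a:=\sqrt{\det\sg(F_a)}\,\sg(F_a)^{-1}$. Its coefficients are defined on all of $B_8$ and satisfy $|a-I|\leq C\eps$.

\begin{lem}\label{lem:slide}
Let $\Omega:=B_2\setminus K$. There is a map $\hF:\Omega\to\A_Q(\R^{k\times n})$, smooth off a relatively closed thin set, with average-free part $\hV$, such that $|\hF|\leq C\eps$, the functions $|\hF|^2,|\hV|^2$ lie in $W^{1,2}_{\rm loc}(\Omega)$, and
\begin{gather}
\bigl||\hV|-|V|\bigr|\leq C\eps^\al\sigma\quad\text{a.e.},\label{eq:close}\\
\int_{B^{1/100}(x)}|D\hF|^2\leq C\int_{B^{1/8}(x)}|DF|^2\leq C\int_{B^{1/6}(x)}|D\hF|^2\quad\text{for }x\in B_{3/2}\setminus K.\label{eq:energies}
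\end{gather}
Moreover, for every bounded $\phi\geq0$ in $W^{1,2}$ with compact support in $\Omega$,
\begin{align}
\int aD|\hF|^2\cdot D\phi+\int\phi|D\hF|^2&\leq C\eps^2\int E|D\hF||D\phi|,\label{eq:subF}\\
\int aD|\hV|^2\cdot D\phi&\leq C\int\sigma^2\bigl(\phi|D\hF|^2+E|D\hF||D\phi|\bigr).\label{eq:subV}
\end{align}
\end{lem}
\begin{proof}
\emph{Step 1: an isometry between two planes.} There is a smooth function $\mathsf B(P,P')\in\R^{n\times k}$, defined for small $P,P'$, such that
\begin{equation}\label{eq:iso}
J^T\sg(P)J=\sg(P'),\qquad\text{where }J:=I+\mathsf B(P,P')(P'-P).
\end{equation}
Indeed, put $U:=T+P$ and $R:=P'-P$, so that $\sg(P')=\sg(P)+U^TR+R^TU+R^TR$. Try $\mathsf B=\sg(P)^{-1}(U+\mathsf CR)^T$, with $\mathsf C$ a symmetric $k\times k$ matrix. Expanding shows that \eqref{eq:iso} holds if
\[
2\mathsf C+(U+\mathsf CR)\,\sg(P)^{-1}(U+\mathsf CR)^T=I .
\]
At $R=0$ this is solvable, and its derivative in $\mathsf C$ is twice the identity. The implicit function theorem gives $\mathsf C$.

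\emph{Step 2: a new projection.} Over $B_8\setminus(K\cup\Sigma_u)$ the graph of $j_1u$ is a finite covering space with locally constant multiplicity. Repeating each component according to its multiplicity gives a $Q$-sheeted covering $\pi:M\to B_8\setminus(K\cup\Sigma_u)$. We regard $v,F,V$ as smooth single-valued functions on $M$, and differentiate in the coordinates $\pi$.

We use the following observation twice. Suppose $G\in\{F,V\}$ has oscillation at most $\delta$ on a ball $B$, as a $Q$-valued map. Then it has oscillation at most $2Q\delta$ on each component of $\pi^{-1}(B)$, because the image of that component is a connected subset of a union of $Q$ closed $\delta$-balls.

Cover $B_{5/2}\setminus K$ by balls $B_j=B^{1/200}(x_j)$ of bounded overlap, with a locally finite partition of unity $\chi_j$ satisfying $|D\chi_j|\leq C/d$. Since $B_j\setminus\Sigma_u$ is connected, $\pi^{-1}(B_j)$ has at most $Q$ components. Let $F_j$ be constant on each component, and equal there to some value of $F$ on that component. Put
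\[
\widetilde F:=\sum_j\chi_jF_j,\qquad\overline F:=\sum_j\chi_jF_a(x_j),\qquad p:=\pi+\mathsf B(\overline F,\widetilde F)\,v\quad\text{on }\pi^{-1}(B_{5/2}).
\]
Then $|p-\pi|\leq C|v|\leq C_0\eps\,d\circ\pi$.

Let $y\in\Omega$, $X\in p^{-1}(y)$ and $x=\pi(X)$. Write $E=E(y)$, $\sigma=\sigma(y)$ and $d=d(y)$. Every $B_j$ containing $x$ lies in $B^{1/40}(y)$. So \eqref{eq:F} and the observation give, at $X$,
\[
|\widetilde F-F|+|\overline F-F_a|+d|D\widetilde F|+d|D\overline F|\leq CE,\qquad|V|+|v|/d\leq C\sigma .
\]
Hence $Dp=I+\mathsf B(F_a,F)(F-F_a)+O(\sigma E)$ at $X$. The same computation at an arbitrary point shows that $|Dp-I|\leq C\eps$ everywhere. Since $|x-y|\leq C\sigma d$, Lemma \ref{lem:centre} gives $F_a(x)=F_a(y)+O(\sigma E)$. By \eqref{eq:iso}, the induced metric of the sheet through $X$, written in the coordinates $p$, is therefore
\begin{equation}\label{eq:metric}
(Dp)^{-T}\sg(F)(Dp)^{-1}=\sg(F_a(y))+O(\sigma E).
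\end{equation}

\emph{Step 3: the fibres of $p$.} Let $\widehat\Sigma$ be the set of points of $\Omega$ of the form
\[
x+\mathsf B\Bigl(\overline F(x),\sum_j\chi_j(x)c_j\Bigr)v^\ell(x),
\]
where $x\in\Sigma_u\cap B_{5/2}\setminus K$, $1\leq\ell\leq Q$, and each $c_j$ is a value of $F_j$. Locally it is a finite union of images of compact thin sets under Lipschitz $Q$-valued maps. So it is thin and relatively closed. Over $\Omega\setminus\widehat\Sigma$ the map $p$ is a proper local diffeomorphism, and hence a finite covering.

Fix $y\in\Omega\setminus\widehat\Sigma$. Let $B':=B^{4C_0\eps}(y)$, so that $p^{-1}(y)\subset\pi^{-1}(B')$, and let $M'$ be a component of $\pi^{-1}(B')$. Let $p_t:=\pi+t(p-\pi)$ for $t\in[0,1]$, and let $\zeta$ be a smooth $n$-form supported very close to $y$. Then $\partial_t(p_t^*\zeta)$ is bounded, and is the differential of a bounded form supported over a compact subset of $B'$. Since $\CH^{n-1}(\Sigma_u\cap B')=0$, its integral over $M'$ vanishes. So $\int_{M'}p^*\zeta=\int_{M'}\pi^*\zeta$. As $\det Dp>0$, the number of points of $p^{-1}(y)$ in $M'$ equals the degree of $\pi|_{M'}$.

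It follows that $p^{-1}(y)$ has exactly $Q$ points $X_1,\dots,X_Q$. Define
\[
\hF(y):=\sum_\ell\mb{F(X_\ell)}.
\]
By \eqref{eq:V} and the observation, $V$ has oscillation at most $C\eps^\al\sigma(y)$ on each $M'$. So after relabelling, $V(X_\ell)=V^\ell(y)+O(\eps^\al\sigma)$. Also $F_a(\pi(X_\ell))=F_a(y)+O(\sigma E)$. This proves \eqref{eq:close}. A change of variables gives \eqref{eq:energies} and $|D\hF|\in L^2_{\rm loc}(\Omega)$. Since $\CH^{n-1}(\widehat\Sigma)=0$, the functions $|\hF|^2$ and $|\hV|^2$ belong to $W^{1,2}_{\rm loc}(\Omega)$.

\emph{Step 4: the inequalities.} The Gauss map of a minimal submanifold is harmonic \cite{RV}, and $F$ is the Gauss map written in a chart of the Grassmannian. Let $\Gamma$ denote the Christoffel symbols in this chart. Off $\widehat\Sigma$ we then have
\[
\dv(a_\ell D\hF^\ell)=b_\ell:=-a_\ell^{ij}\,\Gamma(\hF^\ell)[D_i\hF^\ell,D_j\hF^\ell],
\]
where $a_\ell=\sqrt{\det\widehat g_\ell}\,\widehat g_\ell^{\,-1}$ and $\widehat g_\ell$ is the metric \eqref{eq:metric}. Thus $|a_\ell-a|\leq C\sigma E$. Since $|\hV|\leq C\sigma$, we also have
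\[
|b_\ell|\leq C|D\hF|^2,\qquad|b_\ell-b_{\ell'}|\leq C\sigma|D\hF|^2+C|D\hF||D\hV| .
\]
By (F5) we may test with $\phi\hF^\ell$ or $\phi\hV^\ell$ and sum over $\ell$. The first choice gives
\[
(1-C\eps)\int\phi|D\hF|^2+\frac12\int aD|\hF|^2\cdot D\phi\leq C\eps\int\sigma E|D\hF||D\phi|,
\]
which implies \eqref{eq:subF}. For the second choice, $\sum_\ell\hV^\ell=0$, so all terms independent of $\ell$ drop out. We are left with
\begin{align*}
\int\phi\,aD\hV\cdot D\hV+\frac12\int aD|\hV|^2\cdot D\phi\leq{}&C\int\sigma E|D\hF|\bigl(\phi|D\hV|+\sigma|D\phi|\bigr)\\
&+C\int\phi\,\sigma\bigl(\sigma|D\hF|^2+|D\hF||D\hV|\bigr).
\end{align*}
Young's inequality gives \eqref{eq:subV}.
\end{proof}

Let $K':=K\cap\overline B_{1/8}$. Choose a smooth $\Psi_0$ with $0\leq\Psi_0\leq1$, equal to $0$ near $\overline B_{1/8}$ and to $1$ near $\partial B_1$. Let $\Psi\in\Psi_0+W^{1,2}_0(B_1\setminus K')$ solve $L\Psi=0$ in $B_1\setminus K'$. Then $0\leq\Psi\leq1$, and $c_0:=\inf_{B_1\setminus B_{1/4}}\Psi>0$ by the strong maximum principle.

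\begin{lem}\label{lem:power}
There are $\gamma=\gamma(n)>0$ and $C_u<\infty$ such that $|V|\leq C_u\Psi^\gamma$ in $B_1\setminus K$.
\end{lem}
\begin{proof}
\emph{Step 1: curvature against a Green function.} Fix $y_0\in B_{1/4}\setminus K$ and $0<h<d(y_0)/2$. Put $B_0:=B^{1/100}(y_0)$ and $\varrho:=\mathbf 1_{B_0}/|B_0|$. Define
\[
U':=\{x\in B_1:d>h/4\},\qquad Z:=\{d\leq h\}\cup\{|x|\geq3/4\},\qquad\mu:=d^{-2}\mathbf 1_Z .
\]
Let $\phi\in W^{1,2}_0(U')$ solve $-L\phi+\mu\phi=\varrho$, and extend it by zero. It is bounded and non-negative. By Kato's inequality, $L\phi+\varrho$ is a measure which dominates $\mu\phi$. Its mass is one, since $\phi$ has compact support. In particular $\int\mu\phi\leq1$. Testing this measure with mollifications of $|\hF|^2$ gives
\begin{equation}\label{eq:flux}
-\int aD|\hF|^2\cdot D\phi\leq\sup|\hF|^2\leq C\eps^2 .
\end{equation}
For $x\in B_{3/2}\setminus K$ set
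\[
\varrho^*(x):=\sup_{B^{1/4}(x)}\varrho,\quad\phi^*(x):=\sup_{B^{1/100}(x)}\phi+d(x)^2\varrho^*(x),\quad e(x):=\fint_{B^{1/8}(x)}|DF|^2 .
\]
Then $\int\varrho^*\leq C$ and $e\leq C\eps^2d^{-2}$. The integral $\CI:=\int_{B_{3/2}\setminus K}\phi^*e$ is finite, because $\phi^*$ vanishes near $K$.

Suppose $\psi\in W^{1,2}$ satisfies $0\leq\psi\leq\phi$ and $-L\psi\leq\varrho$. On $B^{1/200}(x)$ we have $E^2\leq Cd(x)^2e(x)$. The mean of $|D\hF|^2$ on this ball is at most $Ce(x)$ by \eqref{eq:energies}. The mean of $|D\psi|^2$ is at most $C\phi^*(x)^2/d(x)^2$ by Caccioppoli's inequality. Integrating over $x$ and using Fubini's theorem, we get
\begin{equation}\label{eq:errors}
\int\bigl(\psi|D\hF|^2+E|D\hF||D\psi|\bigr)\leq C\CI .
\end{equation}

We claim that $\CI\leq C\eps^2$. If $B^{1/4}(x)\subset U'$, Harnack's inequality gives $\phi^*(x)\leq C\inf_{B^{1/6}(x)}\phi+Cd^2\varrho^*(x)$. So by \eqref{eq:energies},
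\[
\phi^*(x)e(x)\leq C\fint_{B^{1/6}(x)}\phi|D\hF|^2+C\eps^2\varrho^*(x).
\]
Otherwise $d(x)\leq h/3$ or $|x|\geq4/5$, and so $B^{1/50}(x)\subset Z$. The local maximum principle for the subsolution $\phi$ then gives
\[
\phi^*(x)e(x)\leq C\eps^2\fint_{B^{1/50}(x)}\mu\phi+C\eps^2\varrho^*(x).
\]
Integrating, $\CI\leq C\int\phi|D\hF|^2+C\eps^2$. By \eqref{eq:subF}, \eqref{eq:flux} and \eqref{eq:errors} with $\psi=\phi$, we have $\int\phi|D\hF|^2\leq C\eps^2+C\eps^2\CI$. The claim follows, with $C$ independent of $y_0$ and $h$.

\emph{Step 2: an approximate maximum principle.} Let $0<t<c_0$ and $\Psi(y_0)\leq\theta t$. Here $\theta\in(0,1)$ is so small that $\Psi<t$ on $B_0$, by Harnack's inequality. Put $\overline\sigma:=\sup\{\sigma(x):x\in B_1\setminus K,\ \Psi(x)\leq t\}$. We show that
\begin{equation}\label{eq:max}
|V(y_0)|^2\leq C(\theta+\eps^{2\al})\,\overline\sigma^2 .
\end{equation}
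Let $U:=\{x\in B_1:d>h,\ \Psi<t\}\subset B_{1/4}$. Let $\psi\in W^{1,2}_0(U)$ solve $-L\psi=\varrho$, and extend it by zero. As $\mu=0$ in $U$, we have $0\leq\psi\leq\phi$. As before, $\nu:=L\psi+\varrho$ is a probability measure. It is carried by $\partial U\subset\{\Psi=t\}\cup\{d=h\}$.

Since $L\Psi=0$ near $\overline U$, we have $\int\Psi\,d\nu=\fint_{B_0}\Psi\leq C\theta t$. Hence $\nu(\{\Psi=t\})\leq C\theta$. Now test $\nu$ with mollifications of $|\hV|^2\leq C\sigma^2$, and use \eqref{eq:subV} and \eqref{eq:errors}:
\[
\fint_{B_0}|\hV|^2\leq\int aD|\hV|^2\cdot D\psi+C\int\sigma^2d\nu\leq C(\eps^2+\theta)\overline\sigma^2+C\sup_{B_1\cap\{d=h\}}\sigma^2 .
\]
The last term disappears as $h\downarrow0$, by \eqref{eq:sigma0}. By \eqref{eq:V}, $|V(y_0)|^2\leq C\fint_{B_0}|V|^2$. Together with \eqref{eq:close} this proves \eqref{eq:max}.

\emph{Step 3: absorption.} Let $s>0$. A Harnack chain gives $m=m(n)\geq2$ such that, for $x\in B_{1/4}\setminus K$ and $z\in B^1(x)$,
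\[
\Psi(z)+s\leq C\bigl(1-|z-x|/d(x)\bigr)^{-m}(\Psi(x)+s).
\]
Put $\gamma:=1/(2m)$ and $A:=\sup_{B_1\setminus K}|V|(\Psi+s)^{-\gamma}<\infty$. Integrate $|V|$ along the segment from $x$ to a nearest point of $K$. Since $m\gamma<1$, we obtain
\[
\sigma(x)\leq CA(\Psi(x)+s)^\gamma\quad\text{for }x\in B_{1/4}\setminus K .
\]
Given $y_0\in B_1\setminus K$, let $t:=(\Psi(y_0)+s)/\theta\geq s$. If $t<c_0$, then $\{\Psi\leq t\}\subset B_{1/4}$ and $\overline\sigma\leq CAt^\gamma$. So \eqref{eq:max} gives
\[
|V(y_0)|^2\leq C(\theta+\eps^{2\al})\theta^{-2\gamma}A^2(\Psi(y_0)+s)^{2\gamma}.
\]
Choose $\theta$, and then $\eps$, so that $C(\theta+\eps^{2\al})\theta^{-2\gamma}\leq1/4$. If instead $t\geq c_0$, then $|V(y_0)|\leq1\leq(\theta c_0)^{-\gamma}(\Psi(y_0)+s)^\gamma$. Hence $A\leq\max\{A/2,(\theta c_0)^{-\gamma}\}$. Let $s\downarrow0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:strong}]
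Fix an integer $q=q(n)$ with $\gamma(q+1)>1$. For $t>0$ and $\chi\in C_c^\infty(B_1\setminus K)$, let $\vartheta:=\min\{1,|V|/t\}^q$ and $\psi:=\vartheta^2\chi^2$. On smooth sheets $\Delta V=D\dv V$. So by (F5),
\[
\int\psi\bigl(|DV|^2-|\dv V|^2\bigr)=-\int|V|\,D|V|\cdot D\psi+\int\dv V\cdot(VD\psi).
\]
We have $D|V|\cdot D\vartheta\geq0$ and $|V||D\vartheta|\leq q\vartheta|DV|$. Hence
\[
\int\psi|DV|^2\leq C\int\psi|\dv V|^2+C\int\vartheta^2|V|^2|D\chi|^2 .
\]
Applying \eqref{eq:stab} to $\vartheta\chi|V|$ gives $\int\psi|V|^2|DF|^2\leq C\eps^2\int(\psi|DV|^2+\vartheta^2|V|^2|D\chi|^2)$. With \eqref{eq:lap} we conclude that
\begin{equation}\label{eq:weighted}
\int_{B_1\setminus K}\vartheta^2\chi^2\bigl(|DV|^2+|V|^2|DF|^2\bigr)\leq C\int\vartheta^2|V|^2|D\chi|^2 .
\end{equation}
By Fatou's lemma, this holds for all $\chi\in W^{1,2}_0(B_1\setminus K)$.

Let $0\leq\zeta\in C^\infty_c(B_{1/8})$. Then $\zeta\Psi\in W^{1,2}_0(B_1\setminus K)$, so $\chi=\zeta\min\{1,\Psi/\tau\}$ is admissible for $\tau>0$. By Lemma \ref{lem:power}, the right side of \eqref{eq:weighted} is at most
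\[
C\int|V|^2|D\zeta|^2+C(u,t,\zeta)\,\tau^{2\gamma(q+1)-2}\int_{B_1}|D\Psi|^2 .
\]
The same lemma shows that $\Psi>0$ wherever $|V|>0$. Also $DV=0$ almost everywhere on $\{|V|=0\}\setminus K$. Letting $\tau\downarrow0$ and then $t\downarrow0$, we get
\[
\int_{B_{1/16}\setminus K}\bigl(|DV|^2+|V|^2|DF|^2\bigr)<\infty .
\]

The maps $j_1v$ and $f$ are continuous and vanish on $K$, and $|Df|\leq C|V||DF|$ off $K$. If $G$ is either of them, the truncations $(1-t/|G|)_+G$ vanish near $K$, are bounded in $W^{1,2}(B_{1/16})$, and converge uniformly to $G$. So $j_1v,f\in W^{1,2}(B_{1/16})$. The map $P\mapsto P+\sfn(P)$ is strongly monotone for $|P|\leq\eps$. Difference quotients in \eqref{eq:avg} therefore give $u_a\in W^{2,2}_{\rm loc}(B_{1/16})$, and so $u\in W^{2,2}_{\rm loc}(B_{1/16})$.

Almost everywhere on $K\cap B_{1/16}$ we have $DV=0$ and $Df=0$. There $D^2u^\ell=D^2u_a$ is symmetric, and solves the system by \eqref{eq:avg} and \eqref{eq:forms}. Thus $u$ is strong in $B_{1/16}$.
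\end{proof}

\subsection{The Order of Vanishing}\label{sec:order}

In this subsection and the next, $u$ is normalised and strong, $K:=\CK_u$, and constants may depend on $u$. We first compute with a general frequency function.

\begin{lem}\label{lem:freq}
Let $w$ be a $Q$-valued $C^1\cap W^{2,2}$ function near $\overline B_r$ with symmetric second derivatives. Let $\sfb\in C^0\cap W^{1,2}$ be a symmetric matrix field with $|\sfb-I|\leq1/2$ and $\sfb x\cdot x=|x|^2$. Put $\CR^\ell:=\dv(\sfb Dw^\ell)$, computed by the product rule, and
\[
\dot w:=Dw\,\sfb x,\qquad\kappa:=|\sfb-I|+|x||D\sfb|,\qquad\varphi:=r^2-|x|^2 .
\]
With all integrals taken over $B_r$, let $H(r):=\int|w|^2$, $\CD(r):=\int\varphi\,\sfb Dw\cdot Dw$ and $N:=\CD/(2H)$. If $H(r)>0$, then
\begin{gather}
\CD=2\int w\cdot\dot w-\int\varphi\,w\cdot\CR,\label{eq:outer}\\
\Bigl|\frac{rH'}{H}-n-2N\Bigr|\leq\frac CH\int\bigl(\varphi|w||\CR|+\kappa|w|^2\bigr),\label{eq:H}\\
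rN'\geq\frac1H\int|\dot w-Nw|^2-\frac CH\int\bigl(\varphi^2|\CR|^2+\kappa\varphi|Dw|^2+N\kappa|w|^2\bigr).\label{eq:N}
\end{gather}
\end{lem}
\begin{proof}
After summing over sheets, the vector fields below are single-valued and $W^{1,2}$, so the divergence theorem applies. The field $\varphi\,w\cdot\sfb Dw$ gives \eqref{eq:outer}. The field $|w|^2\sfb x$ gives
\[
rH'=nH+2\int w\cdot\dot w+O\Bigl(\int\kappa|w|^2\Bigr),
\]
and hence \eqref{eq:H}. Write $e:=\sfb Dw\cdot Dw$. Symmetry of $D^2w$ gives
\[
\dv(e\,\sfb x-2\dot w\cdot\sfb Dw)=(n-2)e-2\CR\cdot\dot w+O(\kappa|Dw|^2).
\]
Multiply by $\varphi$, integrate, and use $r\CD'=2\CD+2\int|x|^2e$. We obtain
\[
r\CD'=n\CD+4\int|\dot w|^2-2\int\varphi\,\CR\cdot\dot w+O\Bigl(\int\kappa\varphi|Dw|^2\Bigr).
\]
Combining these identities with \eqref{eq:outer},
\[
rHN'=2\int|\dot w-Nw|^2-\int\varphi\,\CR\cdot(\dot w-Nw)+O\Bigl(\int\kappa\varphi|Dw|^2+N\int\kappa|w|^2\Bigr).
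\]
Young's inequality gives \eqref{eq:N}.
\end{proof}

\begin{prop}\label{prop:sucp}
If $\|v\|_{L^2(B_r)}=O(r^m)$ as $r\downarrow0$ for every $m$, then $v$ vanishes near $0$.
\end{prop}
\begin{proof}
By \eqref{eq:V} there is $r_0\leq1/8$ with $\omega(0,r)\leq r^2$ for $r\leq2r_0$. For $|x|\leq r_0/100$ define
\[
\rho(x):=\sup\bigl(\{0\}\cup\{s\in(0,r_0]:\omega(x,s)\geq s\}\bigr).
\]
Since $\omega(x,s)\leq(|x|+s)^2$, we have $\rho(x)\leq4|x|^2$. Moreover $\omega(x,s)\leq s$ for $\rho(x)<s\leq r_0$, and $\omega(x,\rho(x))=\rho(x)$ if $\rho(x)>0$.

\textbf{Claim 1:} $E(x,s)\leq Cs$ for all positive $s\in[\rho(x),r_0]$.

Let $w_s$ be given by Lemma \ref{lem:centre} on $B_s(x)$. If $s\leq r_0/2$, then on $B_{s/4}(x)$ we have $|Dw_s-Dw_{2s}|\leq CsE(x,2s)\leq Cs^{1+\al}$. The difference $w_s-w_{2s}$ solves a linear system in divergence form. Its coefficients are close to those of the Laplacian and satisfy scale invariant $C^2$ bounds. So $|D^2w_s-D^2w_{2s}|\leq Cs^\al$ on $B_{s/8}(x)$. Summing over the scales $s,2s,4s,\dots$ gives $|D^2w_s|\leq C$ on $B_{s/8}(x)$. Lemma \ref{lem:centre} and \eqref{eq:V} now give $E(x,s/8)\leq Cs+C\omega(x,s)\leq Cs$. The claim follows, as it is trivial for $s$ comparable to $r_0$.

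\textbf{Claim 2:} Let $r$ be small, let $\varphi$ be $\mathbf 1_{B_r}$ or $(r^2-|x|^2)_+$, and let $\xi$ be $|v|$ or $|V|$. Then
\[
\int\varphi\,\xi^2|DF|^2\leq C\int\varphi\,\xi^2 .
\]

By Claim 1, $|DF|\leq C$ almost everywhere on $\{\rho=0\}$. By Vitali's lemma there are disjoint balls $B_{\rho_j}(x_j)$, with $x_j\in B_r$ and $\rho_j=\rho(x_j)>0$, such that the balls $\widetilde B_j:=B_{5\rho_j}(x_j)$ cover the rest of $B_r$. Let $z_j:=x_j-6\rho_jx_j/|x_j|$. Since $\varphi$ is radially non-increasing, $\varphi\geq\sup_{\widetilde B_j}\varphi$ on $B_{\rho_j}(z_j)$.

For small $r$ we have $\omega(z_j,\rho_j/2)\geq c\rho_j$, with a fixed $c>0$. Otherwise, apply Lemma \ref{lem:blow} to a sequence of offending balls approaching $0$. Since $\omega(x_j,\rho_j)=\rho_j$ and $\omega(x_j,10\rho_j)\leq10\rho_j$, we would obtain a non-zero $V_\infty$ vanishing on a ball.

By \eqref{eq:V}, there is therefore a ball $A_j\subset B_{\rho_j}(z_j)$ of radius $c\rho_j$ on which $c\rho_j\leq|V|\leq7\rho_j$, after decreasing $c$. If $z\in A_j$, then $\rho_j$ is comparable to $|V(z)|$. As the $B_{\rho_j}(x_j)$ are disjoint, the $A_j$ have bounded overlap.

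Applying \eqref{eq:V} on $A_j$ gives $\fint_{A_j}|v|^2\geq c\rho_j^4$, while $|v|$ has oscillation at most $C\rho_j^2$ on $B_{7\rho_j}(x_j)$. So $\sup_{\widetilde B_j}\xi^2\leq C\fint_{A_j}\xi^2$ for both choices of $\xi$. By Claim 1, $\int_{\widetilde B_j}|DF|^2\leq C\rho_j^n$. Hence $\int_{\widetilde B_j}\varphi\,\xi^2|DF|^2\leq C\int_{A_j}\varphi\,\xi^2$, and Claim 2 follows by summing.

Now suppose that $v$ vanishes on no neighbourhood of $0$. Since $\rho(0)=0$, Claim 1 and \eqref{eq:F} give $|F(x)|\leq C|x|$. Apply Lemma \ref{lem:freq} with $w=v$ and
\[
\sfb:=\frac{|x|^2}{\sg(F_a)^{-1}x\cdot x}\,\sg(F_a)^{-1}.
\]
Then $|\sfb-I|\leq C|x|$ and $|D\sfb|\leq C(1+|DF|)$. By \eqref{eq:nondiv}, $|\CR|\leq C(1+|DF|)|V|$. Claim 2 yields
\[
\int\varphi^2|\CR|^2\leq Cr^2\CD,\qquad\int\kappa\varphi|V|^2\leq Cr\CD,\qquad\int\kappa|v|^2\leq CrH .
\]
By \eqref{eq:N}, $N'\geq-CN$, so $N$ is bounded as $r\downarrow0$. By \eqref{eq:H}, $rH'/H\leq C$. Thus $H(r)\geq cr^C$, which contradicts the hypothesis.
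\end{proof}

\subsection{The Size of $\CK_u$}\label{sec:size}

\begin{prop}\label{prop:size}
Suppose $v$ vanishes on no neighbourhood of $0$. Then for some $R>0$ the set $K\cap\overline B_R$ is countably $(n-2)$-rectifiable and, for every $s\in(0,1)$, can be covered by $Cs^{2-n}$ balls of radius $s$.
\end{prop}

We keep this hypothesis for the rest of the subsection. For $y\in K$ let $S_y:=\sg(F_a(y))^{-1/2}$ and $v_y(x):=v(y+S_yx)$. We have $\|S_y^{\pm1}-I\|\leq1/4$. Let $H_y$ and $N_y$ be the functions of Lemma \ref{lem:freq} for $w=v_y$ and $\sfb=I$.

\begin{lem}\label{lem:doubling}
There are $r_1,C,C_2>0$ such that the following holds for $y\in K\cap B_{r_1}$ and $r\leq r_1$. We have $0<H_y(8r)\leq CH_y(r)$, and the function $\Theta(y,r):=N_y(r)+C_2r^{2\al}$ satisfies
\[
0\leq\Theta\leq C,\qquad r\,\partial_r\Theta(y,r)\geq\frac1{H_y(r)}\int_{B_r}|Dv_y\,x-N_y(r)v_y|^2 .
\]
\end{lem}
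\begin{proof}
Put $q_y(r):=H_y(8r)/H_y(r)$. By \eqref{eq:nondiv} and \eqref{eq:F}, on $B_r$ we have $|\Delta v_y|\leq Cr^\al|DV|+C|V||DF|$, with the right side evaluated at $y+S_yx$. Lemma \ref{lem:est} gives $r^4\int_{B_r}|\Delta v_y|^2\leq Cr^{2\al}H_y(8r)$ and $N_y\leq Cq_y$. So wherever $H_y>0$,
\begin{equation}\label{eq:frozen}
rN_y'\geq\frac1{H_y}\int_{B_r}|Dv_y\,x-N_yv_y|^2-Cr^{2\al}q_y,\qquad\frac{rH_y'}{H_y}\leq n+2N_y+Cr^\al q_y^{1/2}.
\end{equation}
It is therefore enough to bound $q_y$.

By Proposition \ref{prop:sucp}, there is $\Lambda_0$ such that $0<\int_{B_{100t}}|v|^2\leq\Lambda_0\int_{B_{t/4}}|v|^2$ for arbitrarily small $t$. For such $t$ and $y\in K\cap B_{t/4}$, both $q_y$ and $N_y$ are at most $\Lambda$ on $[t,8t]$, with $\Lambda$ independent of $t$ and $y$. Put $\Lambda':=8^{n+2\Lambda+4}$, and let $r_*<t$ be the infimum of those $r$ for which $H_y>0$ and $q_y\leq\Lambda'$ on $[r,8t]$.

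If $t$ is small in terms of $\Lambda'$, then \eqref{eq:frozen} gives $N_y\leq\Lambda+1$ and $rH_y'/H_y\leq n+2\Lambda+3$ on $(r_*,8t]$. Hence $q_y\leq\Lambda'/8$ on $(r_*,t]$. By continuity this forces $r_*=0$. Take $r_1=t/4$.
\end{proof}

Write $W(y,r):=\Theta(y,8r)-\Theta(y,4r)$. Let $x_0\in K$ with $|x_0|+r$ small, and let $y\in K\cap B_r(x_0)$. Then $y+S_yB_{r/2}\subset B_{2r}(x_0)\subset y+S_yB_{4r}$. By Lemma \ref{lem:doubling} there is $s\in[4r,8r]$ such that $\lambda_y:=N_y(s)$ satisfies
\begin{equation}\label{eq:pinch}
\int_{B_{2r}(x_0)}|V(x)(x-y)-\lambda_yv(x)|^2\,dx\leq CW(y,r)\int_{B_{2r}(x_0)}|v|^2 .
\end{equation}

Given $x_j\in K$ with $|x_j|+r_j\to0$, normalise $v(x_j+r_j\,\cdot)$ to have norm one in $L^2(B_2)$. By Lemmas \ref{lem:doubling}, \ref{lem:est} and \ref{lem:blow}, a subsequence converges in $C^1_{\rm loc}(\R^n)$. We call the limit $v_\infty$ a \emph{blow-up}. It is non-zero and has vanishing $1$-jet at $0$, so $Dv_\infty\not\equiv Q\mb0$. Hence
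\begin{equation}\label{eq:zero}
Z_\infty:=\{z:|v_\infty(x)|=o(|x-z|)\text{ as }x\to z\}\quad\text{contains $0$ and has dimension at most }n-2 .
\end{equation}

\begin{lem}\label{lem:plane}
There is $C_1$ with the following property. If $x_0\in K$ and $|x_0|+r$ is small, there is an affine $(n-2)$-plane $\Pi$ such that
\[
\dist(y,\Pi)^2\leq C_1r^2W(y,r)\quad\text{for all }y\in K\cap B_r(x_0).
\]
\end{lem}
\begin{proof}
Label the sheets measurably, and let $\|\cdot\|$ be the norm of $L^2(B_{2r}(x_0);(\R^k)^Q)$. Define a linear map on $\R^n\times\R$ by $\mathsf T(e,t):=(rVe+tv)/\|v\|$. We claim that $\mathsf T^*\mathsf T$ has three eigenvalues bounded below by a fixed $c>0$.

If not, there are a blow-up $v_\infty$ and an $(n-1)$-dimensional space of pairs $(e,t)$ with $Dv_\infty e+tv_\infty=0$ in $B_2$. Here $e=0$ forces $t=0$, so the vectors $e$ fill a hyperplane. Along segments in $B_2$ we have $|v_\infty|(x+se)=\exp(-ts)|v_\infty|(x)$. So $Z_\infty$ contains the part of this hyperplane in $B_2$, contrary to \eqref{eq:zero}.

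Let $b:=V(x)(x-x_0)/\|v\|$, and let $\zeta_0$ minimise $\|\mathsf T\zeta-b\|$. By \eqref{eq:pinch}, the point $\zeta_y:=((y-x_0)/r,\lambda_y)$ satisfies
\[
\|\mathsf T(\zeta_y-\zeta_0)\|^2\leq\|\mathsf T\zeta_y-b\|^2\leq CW(y,r).
\]
So $\zeta_y$ lies within $CW(y,r)^{1/2}$ of the affine space through $\zeta_0$ spanned by the lowest $n-2$ eigenvectors of $\mathsf T^*\mathsf T$. Project this space to $\R^n$, undo the scaling, and enlarge it if its dimension has dropped.
\end{proof}

In the next lemma, a plane of dimension $-1$ is the empty set.

\begin{lem}\label{lem:drop}
Given $\theta,\eta\in(0,1)$, there is $\delta\in(0,\eta]$ with the following property. If $x_0\in K$, $|x_0|+r\leq\delta$ and $\Theta(x_0,r/5)\leq\lambda-\eta$, then
\[
\{y\in K\cap B_r(x_0):\lambda-\delta\leq\Theta(y,4r)\leq\Theta(y,8r)\leq\lambda\}
\]
lies within distance $\theta r$ of an affine $(n-3)$-plane.
\end{lem}
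\begin{proof}
Suppose this fails for $\delta_j\downarrow0$, with data $x_j,r_j,\lambda_j$. The set then contains $n-1$ points, each at distance at least $\theta r_j$ from the affine span of the previous ones. The $\lambda_j$ are bounded. Pass to a blow-up $v_\infty$, with $\lambda_j\to\lambda$. The rescaled points converge to points of $\overline B_1$ which span an affine $(n-2)$-plane $\Pi$. By \eqref{eq:pinch}, and by taking affine combinations,
\[
Dv_\infty(x)(x-y)=\lambda v_\infty(x)\quad\text{for all }x\in B_2,\ y\in\Pi .
\]
So $|v_\infty|(y+t(x-y))=t^\lambda|v_\infty|(x)$ for $x\in B_2$, $y\in\Pi\cap B_2$ and $0<t\leq1$. Since $0\in Z_\infty$, all the points $(1-t)y$ lie in $Z_\infty$. By \eqref{eq:zero}, this forces $0\in\Pi$.

Hence $Dv_\infty\,x=\lambda v_\infty$ in $B_2$. Since $S_{x_j}\to I$, \eqref{eq:outer} and the bound on $\Delta v_{x_j}$ from Lemma \ref{lem:doubling} give $\Theta(x_j,r_j/5)\to\lambda$. This is a contradiction.
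\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:size}]
Take $C_1$ from Lemma \ref{lem:plane}, then $\theta,\eta$ from Proposition \ref{prop:cover}, and then $\delta$ from Lemma \ref{lem:drop}. For small $R$, Proposition \ref{prop:cover} applies to $\CS=K\cap\overline B_R$, with $m=n-2$ and $R_0=2R$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main}, \ref{thm:mink}, \ref{thm:compact} and Corollary \ref{cor:sheet}}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:mink} and Corollary \ref{cor:sheet}]
Assume $(\star)_Q$, and let $u$ be a $Q$-valued $C^1$ minimal graph on a ball. By Proposition \ref{prop:strong}, $u$ is strong. Proposition \ref{prop:size} applies, after normalising, at every point of $\CK_u$ which is not interior to $\CK_u$. Such a point is therefore not a limit of interior points, so the interior of $\CK_u$ is relatively closed.

There are thus two cases. Either $u=Q\mb{u_a}$ and $\Sigma_u$ is empty, or the conclusion of Proposition \ref{prop:size} holds near every point of $\CK_u$. In the second case $\CK_u$ is thin and countably $(n-2)$-rectifiable. The same is true of $\Sigma_u\setminus\CK_u$, by Lemma \ref{lem:split} and $(\star)_Q$. This proves $(\star)_{Q+1}$, and hence $(\star)_Q$ for all $Q$.

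Theorem \ref{thm:main}(3) follows from $\B_u\subseteq\Sigma_u$ and (F5). Theorem \ref{thm:mink} follows from Proposition \ref{prop:size} by compactness; when $Q=2$, (F1) gives $\B_u\subseteq\CK_u$. For Theorem \ref{thm:main}(1), split $u$ at a given point by (F1), normalise each piece, and apply \eqref{eq:F}.

We turn to part (2). We can write
\[
\mathscr J(G)=\int_B\bigl(|DG|^2-|\dv G|^2-|\curl G|^2\bigr)+\int_B\bigl(|\curl G|^2+|g(G)^{-1}:DG|^2\bigr).
\]
By (F2) the first integral depends only on the trace. The second is non-negative and vanishes for $G=Du$. So $Du$ is a minimiser.

Suppose that $u=\sum_i\mb{u_i}$ on a ball, with $u_i\in C^1$. Off $\Sigma_u$, continuity of $j_1u_i$ forces $u_i$ to agree locally with one analytic sheet. By (F4), $u_i$ is a weak solution, and hence analytic. This proves Corollary \ref{cor:sheet} and the inclusion $\B_{Du}\subseteq\B_u$.

Conversely, suppose $Du=\sum_i\mb{G_i}$ on a ball $B$, with $G_i\in C^1$. On a dense open set, each $G_i$ is locally the derivative of an analytic sheet. By continuity, $\curl G_i=0$ and $g(G_i)^{-1}:DG_i=0$ in $B$. So $G_i=Dh_i$ for an analytic solution $h_i$. On a small ball in $B\setminus\Sigma_u$, each sheet of $u$ differs from some $h_i$ by a constant. So on that ball $u$ agrees with a sum $u'$ of $Q$ functions analytic on $B$.

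For $t\in\R$ and $\xi\in\R^k$, the functions $\prod_\ell(t-\xi\cdot u^\ell(x))$ are analytic on the dense connected set $B\setminus\Sigma_u$, and together they determine $u(x)$. Hence $u=u'$ on $B$. This proves $\B_u\subseteq\B_{Du}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Luchese \cite[Theorem 12]{Lu2} proves this compactness statement under one hypothesis: that the branch set of every stationary $C^{1,\al}$ multi-valued graph of codimension one has vanishing Sobolev $2$-capacity. That hypothesis is a special case of Theorem \ref{thm:main}(3).
\end{proof}

\appendix
\section{A Covering Argument}

This appendix contains the form of the Naber--Valtorta argument used above. For a measure $\mu$ and an integer $m\geq1$, let
\[
\beta_\mu(y,\tau)^2:=\inf_\Pi\,\tau^{-m-2}\int_{B_\tau(y)}\dist(z,\Pi)^2\,d\mu(z),
\]
where $\Pi$ ranges over affine $m$-planes. We need two theorems.
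\begin{itemize}[leftmargin=3em]
\item[(R1)] \cite[Theorem 3.4]{NV} There are $\delta_0(n),C_0(n)>0$ with the following property. Let $B_{r_j}(y_j)\subset B_2$ be disjoint, and let $\mu=\sum r_j^m\delta_{y_j}$. If $\int_{B_r(x)}\int_0^r\beta_\mu(y,\tau)^2\frac{d\tau}\tau\,d\mu(y)<\delta_0r^m$ for all $B_r(x)\subset B_2$, then $\mu(B_1)\leq C_0$.
\item[(R2)] \cite{AT} Let $\mu$ be the restriction of $\CH^m$ to a compact set $\CS$ of finite measure. If $\int_0^1\beta_\mu(y,\tau)^2\frac{d\tau}\tau<\infty$ for $\mu$-almost every $y$, then $\CS$ is countably $m$-rectifiable.
\end{itemize}

\begin{prop}\label{prop:cover}
Given $C_1$ and $0\leq m<n$, there are $\theta=\theta(n)$ and $\eta=\eta(n,C_1)$ in $(0,1/2)$ with the following property. Let $\CS\subset B_{R_0}$ be compact. Let $\Theta:\CS\times(0,40R_0]\to[0,\infty)$ be bounded, continuous, and non-decreasing in the second variable, and put $W(y,r):=\Theta(y,8r)-\Theta(y,4r)$. Suppose that for some $\delta\in(0,\eta]$ and all $x\in\CS$, $r\leq5R_0$ and $\lambda\in\R$:
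\begin{itemize}
\item[(i)] there is an affine $m$-plane $\Pi$ with $\dist(y,\Pi)^2\leq C_1r^2W(y,r)$ for all $y\in\CS\cap B_r(x)$;
\item[(ii)] if $\Theta(x,r/5)\leq\lambda-\eta$, then the points $y\in\CS\cap B_r(x)$ with $\lambda-\delta\leq\Theta(y,4r)\leq\Theta(y,8r)\leq\lambda$ lie within $\theta r$ of an affine $(m-1)$-plane.
\end{itemize}
Then $\CS$ is countably $m$-rectifiable. Moreover, there is $C$ such that for $0<s\leq R\leq R_0$, every $s$-separated subset of $\CS$ has at most $C(R/s)^m$ points in any ball of radius $R$.
\end{prop}
\begin{proof}
\emph{Step 1: packing.} Let $B_{r_j}(y_j)$ be finitely many disjoint balls with $r_j\leq R\leq R_0$, whose centres lie in $\CS$ and in one ball of radius $R$. Suppose $\Theta(y_j,40R)-\Theta(y_j,r_j)\leq\eta$ for all $j$. We claim that, for small $\eta$,
\begin{equation}\label{eq:pack}
\sum_jr_j^m\leq C_0R^m ,
\end{equation}
where we may assume $C_0\geq1$. If $m=0$ and there are two centres, (i) with $r=2|y_1-y_2|$ gives $1\leq16C_1\eta$, which is false for small $\eta$.

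Let $m\geq1$ and $\mu_t:=\sum_{r_j\leq t}r_j^m\delta_{y_j}$. We show that $\mu_t(B_t(x))\leq C_0t^m$ for all $x$ and all $t\leq R$. This is trivial for small $t$. Assume it for radii up to $t/2$. By covering and disjointness, $\mu_\tau(B_\tau(z))\leq C(n)\tau^m$ for all $z$ and all $\tau\leq4t$.

Let $\nu$ be the restriction of $\mu_t$ to $B_t(x)$, and write $r_z$ for the radius attached to a centre $z$. If $\tau\leq r_y$, then $\beta_\nu(y,\tau)=0$. If $\tau>r_y$, then every centre $z\in B_\tau(y)$ has $r_z<\tau$, and (i) gives
\begin{equation}\label{eq:beta}
\beta_\nu(y,\tau)^2\leq C_1\tau^{-m}\int_{B_\tau(y)}W(z,\tau)\,d\nu(z).
\end{equation}
So for $r\leq2t$, Fubini's theorem gives
\[
\int_{B_r(x')}\int_0^r\beta_\nu^2\,\frac{d\tau}\tau\,d\nu\leq C_1\int_{B_{2r}(x')}\int_{r_z}^r\frac{\mu_\tau(B_\tau(z))}{\tau^m}W(z,\tau)\frac{d\tau}\tau\,d\mu_r(z)\leq C(n)C_1\eta\,r^m .
\]
Here we used $\int_{r_z}^rW(z,\tau)\frac{d\tau}\tau\leq\Theta(z,8r)-\Theta(z,4r_z)\leq\eta$. For small $\eta$, (R1) gives $\nu(B_t(x))\leq C_0t^m$. This proves \eqref{eq:pack}.

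\emph{Step 2: counting.} Fix an $s$-separated set $X\subseteq\CS$. Let $A(\lambda)$ be the least constant such that, for all $x\in\R^n$ and $R\in[s,R_0]$, the set
\[
Y:=\{y\in X\cap B_R(x):\Theta(y,40R)\leq\lambda\}
\]
has at most $A(\lambda)(R/s)^m$ points. It is finite, and it is zero for $\lambda<0$. In this step $C=C(n)$.

Consider first the points of $Y$ with $\Theta(y,R)<\lambda-\eta$. If $R<40s$ there are at most $C$ of them. Otherwise, covering by balls of radius $R/40$ shows that there are at most $CA(\lambda-\delta)(R/s)^m$.

For every other $y\in Y$, let $r_y$ be the least $r\in[s,R]$ with $\Theta(y,r)\geq\lambda-\eta$. Choose disjoint balls $B_{r_j}(y_j)$, with $r_j=r_{y_j}$, such that the balls $B_{5r_j}(y_j)$ cover these points. They satisfy \eqref{eq:pack}. If $r_j\leq s/\theta$, then $B_{5r_j}(y_j)$ contains at most $C\theta^{-n}$ points of $X$.

If $r_j>s/\theta$, then $\Theta(y_j,r_j)=\lambda-\eta$, and (ii) applies with $r=5r_j$. The points of $Y\cap B_{5r_j}(y_j)$ with $\Theta(y,20r_j)\geq\lambda-\delta$ are covered by at most $C\theta^{1-m}$ balls of radius $\theta r_j$. So they number at most $C\theta A(\lambda)(r_j/s)^m$. The remaining ones are covered by $C$ balls of radius $r_j/2$, and number at most $CA(\lambda-\delta)(r_j/s)^m$. Summing over $j$,
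\[
A(\lambda)\leq C\theta A(\lambda)+CA(\lambda-\delta)+C\theta^{-n}.
\]
Choose $\theta$ with $C\theta\leq1/2$. Finitely many iterations bound $A(\sup\Theta)$ independently of $X$ and $s$.

\emph{Step 3: rectifiability.} If $m=0$, then $\CS$ is finite by Step 2. Otherwise, Step 2 shows that the restriction $\mu$ of $\CH^m$ to $\CS$ satisfies $\mu(B_r(x))\leq Cr^m$. By (i), \eqref{eq:beta} holds with $\mu$ in place of $\nu$, for all $y\in\CS$ and $\tau\leq R_0$. Hence
\[
\int\int_0^{R_0}\beta_\mu(y,\tau)^2\frac{d\tau}\tau\,d\mu(y)\leq C\int\int_0^{R_0}W(z,\tau)\frac{d\tau}\tau\,d\mu(z)\leq C\mu(\CS)\sup\Theta<\infty,
\]
and (R2) applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alm} F.~J.~Almgren, \emph{Almgren's Big Regularity Paper}, World Scientific, 2000.

\bibitem{AT} J.~Azzam and X.~Tolsa, Characterization of $n$-rectifiability in terms of Jones' square function: Part II, \emph{Geom. Funct. Anal.} \textbf{25} (2015), 1371--1412.

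\bibitem{BKMW} S.~Becker-Kahn, P.~Minter and N.~Wickramasekera, On the nature of stationary integral varifolds near multiplicity 2 planes, arXiv:2507.13148.

\bibitem{Bel} C.~Bellettini, Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi, \emph{Invent. Math.} \textbf{240} (2025), 1--34.

\bibitem{DLMSV} C.~De Lellis, A.~Marchese, E.~Spadaro and D.~Valtorta, Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps, \emph{Comment. Math. Helv.} \textbf{93} (2018), 737--779.

\bibitem{DLS11} C.~De Lellis and E.~Spadaro, $Q$-valued functions revisited, \emph{Mem. Amer. Math. Soc.} \textbf{211} (2011), no.~991.

\bibitem{DLS16} C.~De Lellis and E.~Spadaro, Regularity of area minimizing currents II: center manifold, \emph{Ann. of Math.} \textbf{183} (2016), 499--575.

\bibitem{GL} N.~Garofalo and F.-H.~Lin, Monotonicity properties of variational integrals, $A_p$ weights and unique continuation, \emph{Indiana Univ. Math. J.} \textbf{35} (1986), 245--268.

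\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{HP} R.~Harvey and J.~Polking, Removable singularities of solutions of linear partial differential equations, \emph{Acta Math.} \textbf{125} (1970), 39--56.

\bibitem{KMW} B.~Krummel, P.~Minter and N.~Wickramasekera, A branch set stratification for stationary varifolds with epsilon-regularity, arXiv:2606.01511.

\bibitem{KW} B.~Krummel and N.~Wickramasekera, Fine properties of branch point singularities: stationary two-valued graphs and stable minimal hypersurfaces near points of density $<3$, arXiv:2111.12246.

\bibitem{Kuk} I.~Kukavica, Quantitative uniqueness and vortex degree estimates for solutions of the Ginzburg--Landau equation, \emph{Electron. J. Differential Equations} (2000), no.~61.

\bibitem{Lu1} M.~Luchese, Perturbative Schauder estimates for $Q$-valued quasilinear elliptic systems and a sharp dimension bound for branch sets of stationary graphs, arXiv:2609.12950.

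\bibitem{Lu2} M.~Luchese, $C^{1,\al}$ regularity of $W^{2,2}$ $Q$-valued maps with small Laplacian, arXiv:2611.17317.

\bibitem{Lu3} M.~Luchese, Sheetwise stationarity for stationary unions of $C^{1,\al}$ graphs, arXiv:2611.26148.

\bibitem{Mor} C.~B.~Morrey, \emph{Multiple Integrals in the Calculus of Variations}, Springer, 1966.

\bibitem{NV} A.~Naber and D.~Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps, \emph{Ann. of Math.} \textbf{185} (2017), 131--227.

\bibitem{OAI} OpenAI, A codimension-one bound for the singular set of a stationary integral varifold, preprint, 2026, \url{github.com/openai/math}.

\bibitem{RV} E.~A.~Ruh and J.~Vilms, The tension field of the Gauss map, \emph{Trans. Amer. Math. Soc.} \textbf{149} (1970), 569--573.

\bibitem{Sim} L.~Simon, \emph{Theorems on Regularity and Singularity of Energy Minimizing Maps}, Birkh\"auser, 1996.

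\bibitem{SW} L.~Simon and N.~Wickramasekera, A frequency function and singular set bounds for branched minimal immersions, \emph{Comm. Pure Appl. Math.} \textbf{69} (2016), 1213--1258.

\bibitem{St} S.~Stanbury, Regularity of $Q$-valued $C^1$ harmonic functions with applications to stable minimal hypersurfaces, arXiv:2611.14409.

\bibitem{WZ} G.~Wang and X.~Zhang, Regularity of branched stable minimal immersed hypersurfaces, arXiv:2607.29632.

\end{thebibliography}
\end{document}
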